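\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newcommand{\FX}{{\mathfrak{X}}}
\newcommand{\SF}{{\mathcal{F}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\D}{{\mathbb{D}}}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\begin{document}

\title{Smooth volume--preserving vector fields without periodic orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a $C^\infty$ Hamiltonian plug in dimension $4$. It follows that every homotopy class of non--singular vector fields on a closed oriented $3$--manifold contains a $C^\infty$ volume--preserving field without closed orbits, and that $\R^4$ contains a $C^\infty$ sphere without closed characteristics. We also show that the weak homotopy equivalence of Peralta--Salas, del Pino and Presas for foliated vector fields is a homotopy equivalence.
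\end{abstract}

\maketitle

\section{Introduction}

Seifert \cite{Sei} asked whether a non--singular vector field on $\mathbb S^3$ must have a closed orbit. Wilson \cite{Wil} introduced plugs, with which he removed all closed orbits in dimension at least $4$, and all but finitely many in dimension $3$. The remaining ones were removed by Schweitzer \cite{Sch} in class $C^1$ and by K.~Kuperberg \cite{Kup} in class $C^\infty$.

Let $(M,\SF)$ be a closed foliated manifold with leaves of dimension $n\geq 3$. Write $\FX_{ns}(M,\SF)$ for the space of smooth non--singular vector fields tangent to $\SF$, with the $C^\infty$--topology, and $\FX_{no}(M,\SF)$ for the subspace of fields without closed orbits. Peralta--Salas, del Pino and Presas \cite{PPP} proved that the inclusion
\[ \iota:\FX_{no}(M,\SF)\longrightarrow \FX_{ns}(M,\SF) \]
is a weak homotopy equivalence. If $M$ is a single $3$--dimensional leaf, surjectivity on $\pi_0$ is K.~Kuperberg's theorem.

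The plugs behind these results trap open sets of orbits, so by Poincar\'e recurrence the resulting fields preserve no volume. In dimension $3$, conservative plugs without closed orbits were known only in low regularity. G.~Kuperberg \cite{KuG} found volume--preserving fields of class $C^1$ without closed orbits on all $3$--manifolds. Ginzburg and G\"urel \cite{GG} found a sphere of class $C^2$ in $\R^4$ without closed characteristics. Smooth Hamiltonian examples exist in $\R^{2n}$ for $n\geq3$ \cite{Gin,Her,Ker}. To our knowledge, the smooth volume--preserving problem on $\mathbb S^3$ and the smooth Hamiltonian problem in $\R^4$ have remained open. Our main results settle both.

\begin{theorem}\label{thm:vol}
Let $M$ be a closed oriented $3$--manifold with a volume form $\mu$. Every non--singular vector field on $M$ is homotopic, through non--singular fields, to a $C^\infty$ field that preserves $\mu$ and has no closed orbits.
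\end{theorem}

\begin{theorem}\label{thm:ham}
Let $Y$ be a closed smooth hypersurface with finitely many closed characteristics in a symplectic $4$--manifold. An isotopy supported in finitely many arbitrarily small balls takes $Y$ to a $C^\infty$ hypersurface without closed characteristics. In particular, some proper $C^\infty$ function on $\R^4$ has a regular level, diffeomorphic to $\mathbb S^3$, that carries no periodic orbit.
\end{theorem}

Together with \cite{PPP}, Theorem \ref{thm:vol} shows that every field without closed orbits on such an $M$ can be deformed, through fields without closed orbits, to a volume--preserving one. For arbitrary foliations, a separate and softer argument strengthens the conclusion of \cite{PPP}.

\begin{theorem}\label{thm:fol}
If $n\geq 3$, then $\iota$ is a homotopy equivalence. More precisely, there is a homotopy $h_\tau$ of $\FX_{ns}(M,\SF)$ such that $h_0$ is the identity, every $h_\tau$ maps $\FX_{no}(M,\SF)$ into itself, and $h_1$ takes values in $\FX_{no}(M,\SF)$.
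\end{theorem}

\begin{remark}
One would like $\iota$ to remain a weak equivalence when both spaces are restricted to leafwise volume--preserving fields. This is not proved here: Theorem \ref{thm:vol} concerns one leaf and $\pi_0$. Our plug contains invariant solid tori with a fixed irrational rotation number, and we do not know how to deform it to the trivial plug without creating closed orbits.
\end{remark}

The plug is obtained by inserting an integrable plug into itself. Self--insertion, the radius inequality and the matching of entries with exits are ideas of K.~Kuperberg \cite{Kup}; see also \cite{Ghy}. Integrable conservative plugs appear in \cite{KuG}. The new point is that the radius inequality is needed only along orbits that start in the inserted region. We let it fail on a set that those orbits never visit, and this makes the insertion compatible with the preservation of area.

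\section{Setup and applications}

Smooth means $C^\infty$. On a $3$--manifold with volume form $\mu$, the map $X\mapsto i_X\mu$ identifies non--singular $\mu$--preserving fields with closed, nowhere vanishing $2$--forms. The orbits are the leaves of the kernel. A symplectic form in dimension $4$ restricts to such a form on any hypersurface, and the leaves are then called characteristics.

Give $\R^4=\mathbb C\times\R^2$ coordinates $(\zeta;z,s)$ and the symplectic form $\Omega=\Omega_{\mathbb C}+ds\wedge dz$. The characteristics of $Y_0=\{s=0\}$ are the lines $\zeta=\mathrm{const}$, which we orient by $\partial_z$. Essentially as in \cite{GG}, a smooth hypersurface $Y\subset\R^4$ is a \emph{Hamiltonian plug} if:
\begin{enumerate}
\item[i.] $Y$ is the image of $Y_0$ under a compactly supported isotopy of $\R^4$;
\item[ii.] a characteristic arriving from $z=-\infty$ along $\zeta=\zeta_0$ either leaves towards $z=+\infty$ along the same line, or is bounded in forward time, in which case it is called trapped;
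\item[iii.] $Y$ has no closed characteristics;
\item[iv.] some characteristic is trapped.
\end{enumerate}

\begin{proposition}\label{prop:plug}
Hamiltonian plugs exist.
\end{proposition}

This is proved in Section \ref{sec:plug}. We first derive Theorems \ref{thm:vol} and \ref{thm:ham} from it.

\begin{proof}[Proof of Theorem \ref{thm:ham}]
Choose a point on each closed characteristic, and disjoint small Darboux charts around these points in which $Y=Y_0$. Homotheties and translations in $\zeta$ take plugs to plugs. So we can place a plug in each chart in such a way that the closed characteristic enters it along a trapped line.

By (iii.), no closed characteristic of the new hypersurface lies inside a plug. By (ii.), any other one would give a closed characteristic of $Y$ that avoids all trapped lines, and there is none. For the last assertion, take for $Y$ an irrational ellipsoid, which has two closed characteristics.
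\end{proof}

For Theorem \ref{thm:vol} we need a suitable starting field in each homotopy class. G.~Kuperberg proved that every closed $3$--manifold carries a smooth non--singular volume--preserving field with finitely many closed orbits \cite[Theorem 2 and \S3]{KuG}. Only the associated $2$--form matters, so the volume form may be prescribed. We adjust the homotopy class by an analogue of the Lutz twist, modelled on Hill's vortex.

\begin{lemma}\label{lem:lutz}
Every homotopy class of non--singular fields on $M$ contains a smooth $\mu$--preserving field with finitely many closed orbits.
\end{lemma}

\begin{proof}
Let $g$ be smooth and non--decreasing, with $g(\rho)=\rho-1$ for $\rho\leq 3/2$ and $g(\rho)=1$ for $\rho\geq3$. Put $H(r,z)=r\,g(r^2+z^2)$. Its critical points are the saddles $(0,\pm1)$ and the extrema $(\pm1/\sqrt3,0)$, all non--degenerate, and $H_r>0$ outside the closed unit disc. With $\theta\in\R/\Z$, consider
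\[ V=-H_z\,\partial_r+f(r,z)\,\partial_\theta+H_r\,\partial_z,\qquad f=f_0+f_1. \]
It is divergence free, with $2$--form $dH\wedge d\theta+f\,dz\wedge dr$.

Take $f_0$ odd in $z$, supported near the saddles and non--zero at them. Take $f_1=\alpha\chi/T(H)$, where $\alpha>0$ is irrational and $\chi\geq0$ is supported in the open unit disc and positive on the segment joining the extrema. Here $T(c)$ is the time integral of $\chi$ along $\{H=c\}$. This function is smooth and positive, including at $0$ and at the extremal values.

By symmetry, $f_0$ contributes nothing to the total change of $\theta$ along a component of $\{H=c\}$ with $c\neq 0$. Hence orbits that cross the model leave with the $(r,\theta)$ they entered with, and $\theta$ changes by $\alpha$ around each closed level curve. The only closed orbits are the four circles over the critical points. The field points along $+\partial_\theta$ exactly over the two extrema and one saddle, so the map $(r,z)\mapsto V/|V|$ has degree $\pm1$.

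Let $X$ be $\mu$--preserving with finitely many closed orbits, and assume $M$ connected. A generic knot $K$ is nowhere tangent to $X$, so it has a neighbourhood with coordinates $(r,\theta,z)$ in which $i_X\mu=dr\wedge d\theta$. Insert a rescaled copy of the model there. The number of closed orbits stays finite, and the primary difference class between the old and new fields is $\pm\mathrm{PD}[K]\in H^2(M;\Z)$. We can therefore reach any prescribed homotopy class over the $2$--skeleton.

What remains is a modification in a ball by an element of $\pi_3(\mathbb S^2)=\Z$; see \cite[\S4.2]{Gei}. Take for $K$ a round horizontal circle in a flowbox, so that the modified field is invariant under rotations about the vertical axis. Generically, the preimage of $-\partial_z$ consists of unlinked horizontal circles, each with framing $\pm1$ according to the local degree of the meridional map. So the Hopf invariant is $\pm1$. Reflection in a vertical plane gives the other sign. Finitely many such insertions finish the proof.
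\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vol}]
Start with a field $X$ given by Lemma \ref{lem:lutz}. Let $\Psi_t$ be an isotopy as in (i.) for a Hamiltonian plug. The forms $\omega_t=(\Psi_t^*\Omega)|_{Y_0}$ are closed, nowhere zero, and standard outside a compact set. Near any point of $M$ there are coordinates in which $i_X\mu=\omega_0$. Insert a rescaled copy of $\omega_t$ on each closed orbit, so that for $t=1$ the orbit is trapped. This is a homotopy through non--singular $\mu$--preserving fields. The final field has no closed orbits, by the argument used for Theorem \ref{thm:ham}.
\end{proof}

\section{Construction of the Hamiltonian plug}\label{sec:plug}

We first build a rotation invariant hypersurface with eight closed characteristics. We then run a thin band through all eight, and use the band to insert the hypersurface into itself.

\subsection{An integrable plug}

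Let $\theta\in\R/\Z$ be the angle of $\zeta$ and put $I=\pi|\zeta|^2-a$, where $a>0$ will be large. Then $\Omega=dI\wedge d\theta+ds\wedge dz$. A surface $\Sigma=\{G(z,s,I)=0\}$ that is independent of $I$ near $I=-a$ defines a rotation invariant hypersurface. Its characteristics solve
\[ \dot z=G_s,\qquad \dot s=-G_z,\qquad \dot\theta=G_I,\qquad \dot I=0. \]
They lie over the level curves $\Sigma_I\subset\R^2$. The \emph{advance} along an arc of $\Sigma_I$ is the total change of $\theta$ above it. Call a curve \emph{long} if it is an embedded line equal to the $z$--axis outside a compact set. For a family $c_I$ of regular closed or long components, the equations give
\begin{equation}\label{eq:adv}
\text{advance along }c_I=-\frac{d}{dI}\int_{c_I}s\,dz .
\end{equation}

The singular points of $\Sigma_0$ will be of two kinds, chosen so that the divergent parts of their advances cancel.

\begin{lemma}\label{lem:time}
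Let $F$ be $xy(x^2+y^2)$ or $\kappa\, y(y^2+x^4)$. Fix a short transversal to each half--axis $\beta$ contained in $\{F=0\}$. For small $h\neq0$, the Hamiltonian flow of $F$ runs along $\{F=h\}$ from the transversal of $\beta$ to the next one, that of $\beta'$, in time
\[ c\,|h|^{-1/2}-\tau_\beta(h)-\tau_{\beta'}(h). \]
The functions $\tau_\beta$ are smooth on a full neighbourhood of $0$. For a suitable $\kappa>0$, the constant $c>0$ is the same for both functions.
\end{lemma}

\begin{proof}
Take $\kappa=1$, and let $\eta$ be the inverse of $t\mapsto t+t^3$. Near the positive $x$--axis, the level $h$ is $y=x\,\eta(hx^{-4})$ in the first case and $y=x^2\eta(hx^{-6})$ in the second. There $|\dot x|$ equals $x^3(1+3\eta^2)$ and $x^4(1+3\eta^2)$, respectively. So the time $\tau_\beta(h)$ between the transversal and infinity is finite and smooth in $h$. The other half--axes follow by symmetry.

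Each component of $\{F=h\}$ is thus traversed in finite total time, which by symmetry depends only on $|h|$. The scalings $(\lambda x,\lambda y)$ and $(\lambda x,\lambda^2y)$ multiply $h$ by $\lambda^4$ and $\lambda^6$, and multiply time by $\lambda^{-2}$ and $\lambda^{-3}$. In both cases the total time is therefore $c|h|^{-1/2}$. Multiplying $F$ by $\kappa$ multiplies $c$ by $\kappa^{-1/2}$.
\end{proof}

\begin{proposition}\label{prop:int}
There are a surface $\Sigma$, whose hypersurface $Y_1$ satisfies {\rm(i.)} and {\rm(ii.)}, an open disc $D\subset\Sigma$ with smooth boundary $\partial D\subset\Sigma_0$, and constants $m,T>0$, with the following properties.
\begin{enumerate}
\item[(a)] $\Sigma$ agrees with $\{s=0\}$ near $\{I\geq m\}\cup\{|z|\geq T\}$. For $I\neq0$, the set $\Sigma_I\setminus\overline D$ is one long curve, with advance $0$. The set $\Sigma_0\setminus\overline D$ consists of two half--lines, and characteristics over them never reach $\overline D$.
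\item[(b)] The open set $U=D\times\R/\Z$ and its boundary are invariant. There are exactly eight closed characteristics, each a $\theta$--circle. Two lie in $U$. The other six lie over points of $\partial D$, near each of which $\Sigma$ has coordinates $(x,y)$ with $D=\{y<0\}$ and $|I|\leq \mathrm{const}\cdot|y|$.
\item[(c)] There is a regular point $n_0\in\partial D$ of $I$ near which $D=\{I<0\}$. The advance from $z=-T$ to a point of a long curve, defined near $n_0$ for $I>0$, extends smoothly to $I=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{The level zero.} Let $\Theta\subset\R^2$ be the union of a long curve and a smooth oval that meets it orthogonally in exactly two points $P_1,P_2$. Its edges are two tails, the segment $e_0$ inside the oval, and the upper and lower arcs $e_+,e_-$ of the oval. Bending a tail, arrange that $\int s\,dz=0$ along the path formed by the tails and $e_+$. Mark two interior points on $e_+$ and two on $e_-$. We take the edges to be straight near these four points and near the $P_i$.

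Choose a smooth function $F(z,s)$ that equals $s$ outside a compact set, has zero set $\Theta$, and changes sign across every edge. We require $dF\neq0$ on $\Theta$ away from the six special points. At those points, in Euclidean coordinates in which the oval is $\{y=0\}$, we require
\[ F=\pm xy(x^2+y^2)\ \text{ at }P_1,P_2,\qquad F=\pm\kappa\, y(y^2+x^4)\ \text{ at the marked points.}\]
The flow of $F$ goes forwards along the tails and $e_\pm$, and backwards along $e_0$.

\emph{Levels near zero.} Let $b(z,s)$ be supported near the six points, equal to $1$ near $P_1,P_2$ and to $-1$ near the marked points. On each edge $e_i$, $i\in\{0,+,-\}$, choose a small symplectic chart $(x,y)$, away from the support of $b$, in which $F=y$ and $\dot x=1$. Let $\chi_i$ be a bump function in this chart that depends only on $x$ near $y=0$ and has $\int\chi_i(x,0)\,dx=1$. Put
\[ G=F-I\,b-\sum_i k_i(I)\chi_i,\qquad k_i(0)=0. \]
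For small $\varepsilon$, the equation $G=0$ defines a smooth surface over $|I|\leq\varepsilon$. Near the six points it is the graph $I=\pm F$, and these are the only critical points of $I$ on it.

For $I>0$ the level consists of a long curve following the tails and $e_+$, and a closed curve following $e_0$ and $e_-$. For $I<0$ the roles of $e_+$ and $e_-$ are exchanged. Each of these curves turns one corner at each $P_i$, where $\dot\theta=-1$. Each also passes two marked points, where $\dot\theta=1$. By Lemma \ref{lem:time}, the terms $c|I|^{-1/2}$ cancel.

Attribute each term $\tau_\beta$ to the edge containing $\beta$. We obtain functions $A_t$, for the tails, and $A_0,A_+,A_-$, all smooth across $I=0$. For $\pm I>0$, the advance is $A_t+A_\pm$ on the long curve and $A_0+A_\mp$ on the closed one. The term $k_i\chi_i$ adds $-k_i'$ to $A_i$ and changes nothing else. So we can choose the $k_i$ to achieve
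\[ A_+=A_-=-A_t,\qquad A_0=A_t-\alpha, \]
with $\alpha>0$ irrational. The long curves now have advance $0$ and the closed curves have advance $-\alpha$.

By \eqref{eq:adv}, $\int s\,dz$ is constant on the long curves on either side of $I=0$, and it vanishes for $I>0$. The closed curves run counterclockwise for $I>0$ and clockwise for $I<0$. Hence for $\pm I>0$ they enclose area $S_\pm-\alpha|I|$, with constants $S_\pm>0$.

\emph{The remaining levels.} Choose a smooth non--decreasing function $\lambda(I)\leq\min(I,\varepsilon)$, equal to $I$ near $\varepsilon/2$ and constant for $I\geq\varepsilon$. For $I\geq\varepsilon/2$ use the long curve of level $\lambda(I)$. Parametrise the disc bounded by the closed curve of level $\lambda(I)$ by a round disc, preserving area and smoothly in $\lambda(I)$. As closed curve of level $I$, take the image of the concentric circle of area $S_+-\alpha I$, until it shrinks to a point. This caps off the closed curves with a non--degenerate maximum of $I$.

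Above the cap, deform the long curve to the $z$--axis through long curves with $\int s\,dz=0$. Any isotopy can be corrected to have this property by a bump far out on the axis. For $I<0$, cap off the closed curves in the same way and then keep the long curve fixed. Take $a$ so large that the cap lies in $I>-a$. By \eqref{eq:adv}, the advances remain $0$ and $-\alpha$.

The closed level curves, the two extrema and the interior of $e_0$ form an open disc $D\subset\Sigma$ bounded by the oval. Properties (a) and (ii.) are clear. Since $\alpha$ is irrational, the closed characteristics are the circles over the eight critical points of $I$. The local models give the rest of (b).

For (c), take $n_0$ on $e_+$ between its two marked points. To get near $n_0$, a long curve turns one corner and passes one marked point, so the singular terms cancel.

Finally, $\Sigma$ is a properly embedded half--plane in the half--space $I\geq-a$, standard outside a compact set. By the Schoenflies and Alexander theorems it is isotopic to $\{s=0\}$ with compact support, through surfaces independent of $I$ near $I=-a$. This gives (i.).
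\end{proof}

\subsection{The band}

Let $X$ be a field directing the characteristics of $Y_1$, equal to $\partial_z$ near $\{I\geq m\}\cup\{|z|\geq T\}$, and let $\Phi_t$ be its flow. By (c), there is a smooth arc $n:[0,m]\to\Sigma$ with $n(0)=n_0$, such that $n(I)$ lies on the long curve of level $I$ for $I>0$ and has $z=0$ for $I$ near $m$. The advance $\vartheta(I)$ from $z=-T$ to $n(I)$ is smooth on $[0,m]$ and vanishes near $m$.

Choose an embedded arc $\Gamma:[m,u_1]\to Y_1$, nowhere tangent to $X$, made of three consecutive parts.
\begin{enumerate}
\item It leaves the point $(I,\theta,z)=(m,0,0)$ radially, travels in $\{z=0,\ I>m\}$, and arrives at $(m,\frac12,0)$.
\item It descends along $I\mapsto\big(n(I),\ \theta=\vartheta(I)+\frac12\big)$ to $\partial U$, which it crosses transversely.
\item It then meets all eight closed orbits. It stays in $U$, except that it touches each of the six closed orbits in $\partial U$, along the parabola $\{y=-x^2,\ \theta=\mathrm{const}\}$.
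\end{enumerate}
The third part exists because $U$ is a connected $3$--manifold, in which generic arcs are embedded and nowhere tangent to $X$. We are free to choose the direction in which each parabola is traversed.

Thicken $\Gamma$ to an embedded band $j:[m,u_1]\times[-w_0,w_0]\to Y_1$ with
\[ j(u,0)=\Gamma(u),\qquad j^*\Omega=du\wedge dv. \]
It is transverse to $X$. We take it inside $\{z=0\}$ along the first part, with $j(u,v)=(I=u,\theta=v,z=0)$ for $u$ near $m$. Near the six tangencies we take it inside $\{\theta=\mathrm{const}\}$. The directions of the parabolas are chosen so that $\{v>0\}$ is the side $\{y>-x^2\}$.

Let $\ell(u)>0$ be a smooth function that equals $T$ near $u=m$, decreases along the first part of $\Gamma$, and is a small constant before that part ends. If this constant and $w_0$ are small, the points $\Phi_t(j(u,v))$ with $|t|\leq\ell(u)$ form an embedded flowbox. Fix $u_0\in(-a,0)$, and for $w\leq w_0$ put $R_w=[u_0,u_1]\times[-w,w]$. Define disjoint embeddings $j^\pm:R_w\to Y_1$ by
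\[ j^\pm(u,v)=\begin{cases}(I=u,\ \theta=v,\ z=\pm T), & u\leq m,\\ \Phi_{\pm\ell(u)}(j(u,v)), & u\geq m.\end{cases} \]
Both pull $\Omega$ back to $du\wedge dv$. An orbit \emph{crosses} $p\in R_w$ if $u(p)>m$ and it runs through the flowbox from $j^-(p)$ to $j^+(p)$.

For $q\in R_w$ with $u(q)\neq0$, the orbit of $j^-(q)$ reaches $j^+(q)$. We call this segment both the \emph{forward} and the \emph{backward passage} of $q$. If $u(q)=0$, the forward passage is the forward half--orbit of $j^-(q)$, and the backward passage is the backward half--orbit of $j^+(q)$. All passages lie in one compact set. Apart from its endpoints, a passage meets $j^\pm(R_w)$ only when it crosses points of $R_w$. If $u(q)>m$, there are no such further meetings.

\begin{lemma}\label{lem:band}
There are $C>0$ and an interval $[u',u'']\subset(m,u_1)$ such that, for all small $w$:
\begin{enumerate}
\item[(a)] every closed orbit of $X$ crosses a point of $[u',u'']\times\{0\}$;
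\item[(b)] if a passage of $q\in R_w$ crosses $p=(u,v)\in R_w$ between its endpoints, then $u\in[u',u'']$, $v>0$ and $u(q)\leq Cv$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $[u',u'']$ to contain in its interior the parameters at which $\Gamma$ meets the closed orbits. This gives (a).

In (b) we have $u(q)\leq m$. The passage lies in $\{I=u(q)\}$, avoids $\overline U$, and contains $j(p)$. Along the first part of $\Gamma$ the band lies in $\{I>m\}$, except near the junction with the second part.

Consider next a point close to the second part, outside $\overline U$ and with $I\leq m$. It lies over a long curve with $I>0$. By the definition of $\vartheta$ and Proposition \ref{prop:int}(c), its orbit came through $z=-T$ with angle close to $\frac12$. The passage of $q$ came through with angle $|\theta|\leq w$. So for small $w$ this point is not $j(p)$.

Along the third part, the band lies in $U$ except near the six tangencies. Hence $j(p)$ is near one of them, and $y>0$ there. The functions $v$ and $y+x^2$ are defining functions of the parabola with the same sign. Therefore $v>0$ and
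\[ |u(q)|=|I|\leq \mathrm{const}\cdot y\leq \mathrm{const}\cdot(y+x^2)\leq Cv, \]
with constants independent of $w$.
\end{proof}

\subsection{The self--insertion}

\begin{lemma}\label{lem:finger}
There is $\nu>0$ with the following property. For every $w>0$ there is a diffeomorphism $\sigma$ of $R_w$, generated by a time--dependent Hamiltonian with compact support in the interior and of $C^0$--size $O(w)$, such that
\[ u\circ\sigma=0\ \text{ on }[u',u'']\times\{0\},\qquad u\circ\sigma\geq \nu v/w\ \text{ on }[u',u'']\times[0,w]. \]
\end{lemma}

\begin{proof}
First let $w=1$. Push a thin finger out of the segment $\{u=0\}$ to the right, so that its upper side contains $[u',u'']\times\{0\}$. Compensate the area by a bulge into $\{u<0\}$. The resulting arc agrees with $\{u=0\}$ near its ends, divides the area in the same proportion, and has $[u',u'']\times(0,1]$ on its right.

By Moser's argument, a compactly supported area--preserving diffeomorphism $\sigma_1$ takes this arc to $\{u=0\}$. The group of such diffeomorphisms of a disc is connected, so $\sigma_1$ is generated by a compactly supported Hamiltonian $K_t$. The function $u\circ\sigma_1$ is positive on $[u',u'']\times(0,1]$. It vanishes on $[u',u'']\times\{0\}$, with positive $v$--derivative. So it is at least $\nu v$ for some $\nu>0$.

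For general $w$, conjugate $\sigma_1$ by $(u,v)\mapsto(u,wv)$. The conjugate is generated by $wK_t(u,v/w)$.
\end{proof}

Take $w$ small, with $\nu/w>C$. Lemmas \ref{lem:band} and \ref{lem:finger} give our version of the radius inequality:
\begin{equation}\label{eq:radius}
\text{if a passage of $q$ crosses $p$ between its endpoints, then } u(\sigma p)>u(q).
\end{equation}
They also give:
\begin{equation}\label{eq:closed}
\text{every closed orbit of $X$ crosses some $p$ with } u(\sigma p)=0.
\end{equation}

Fix, independently of $w$, two short disjoint flowboxes, one ending on $j^-(R_{w_0})$ and one starting on $j^+(R_{w_0})$. Each has a neighbourhood in $\R^4$ with coordinates $(u,v,t,r)$ in which $\Omega=du\wedge dv+dr\wedge dt$ and $Y_1=\{r=0\}$. Replace $\{r=0\}$ by the graph of a time--dependent Hamiltonian, so that the holonomy becomes $\sigma$ in the first box and $\sigma^{-1}$ in the second. These Hamiltonians have size $O(w)$, so for small $w$ the graphs fit in the fixed neighbourhoods. We obtain a smooth embedded hypersurface $Y_2$ satisfying (i.).

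The characteristics of $Y_2$ correspond to \emph{broken orbits}. These follow $X$, but make a jump whenever they arrive at $j^\pm(R_w)$:
\begin{itemize}
\item an \emph{entry at $p$} is a jump from $j^-(p)$ to $j^-(\sigma p)$;
\item an \emph{exit at $p$} is a jump from $j^+(\sigma p)$ to $j^+(p)$.
\end{itemize}
Match entries with later exits as opening and closing parentheses are matched. Reversing time exchanges entries with exits, and forward with backward passages.

\begin{lemma}\label{lem:match}
Consider an entry at $p$ on a broken orbit.
\begin{enumerate}
\item[(a)] If it is matched, then it is matched with an exit at $p$, and $u(\sigma p)\neq0$.
\item[(b)] Suppose a later jump is an entry at $p'$, and the jumps in between are matched among themselves. Then the forward passage of $\sigma p$ crosses $p'$ between its endpoints.
\end{enumerate}
The same holds with time reversed.
\end{lemma}

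\begin{proof}
We use induction on the number of intermediate jumps. After the entry, the broken orbit starts along the forward passage of $q=\sigma p$. Suppose that the jumps that follow, up to some moment, are matched among themselves. The first outermost pair begins where the passage reaches some $j^-(p')$, so the passage crosses $p'$. By induction the pair ends at $j^+(p')$, which is again on the passage. The same applies to the later outermost pairs.

So at that moment the broken orbit is still on the passage of $q$. Its next jump is either an entry at a point crossed by the passage, or an exit from the endpoint $j^+(q)$. That endpoint is reached only if $u(q)\neq0$, and the exit from it is an exit at $p$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:plug}]
We check (ii.)--(iv.) for $Y_2$.

Consider a broken orbit arriving from $z=-\infty$. If some entry is never matched, then from that time on the orbit lies on passages, as in the proof of Lemma \ref{lem:match}. So it is trapped. Otherwise, by Lemma \ref{lem:match}(a), it follows an orbit of $X$ except for excursions that lead from a point $j^-(p)$ to $j^+(p)$. There is no unmatched exit, since an $X$--orbit from $z=-\infty$ reaches $j^+(p)$ only through $j^-(p)$. If $u(p)>m$, the excursion has the same endpoints as a segment of the $X$--orbit. If $u(p)\leq m$, it leads from $z=-T$ to $z=T$ with the same $\zeta$, and the orbit then leaves vertically. Thus (ii.) for $Y_1$ implies (ii.) for $Y_2$.

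An $X$--orbit arriving with $I=0$ and $\theta=\frac14$ is trapped and misses $j^-(\{u\leq m\})$. By the previous paragraph, the corresponding broken orbit is trapped too. This is (iv.).

Now suppose that a broken orbit is closed. Let $d$ be the number of entries minus the number of exits in one period.

If $d>0$, some entries are never matched, and these recur periodically. List them in order as entries at $p_1,p_2,\dots$. Between two consecutive ones, the jumps are matched among themselves. By Lemma \ref{lem:match}(b) and \eqref{eq:radius},
\[ u(\sigma p_1)<u(\sigma p_2)<\cdots, \]
which contradicts periodicity. The case $d<0$ is the same with time reversed.

If $d=0$, start the period at a moment when the running count of entries minus exits is least. The jumps of the period, if there are any, are then matched among themselves. Each outermost entry is at a point $p$ with $u(p)>m$, because an orbit that arrives at $j^-(p)$ with $u(p)\leq m$ comes straight from $z=-\infty$. Replace each outermost excursion by the flowbox segment from $j^-(p)$ to $j^+(p)$. We obtain a closed orbit of $X$. Every point $p$ that it crosses comes from a matched entry, so $u(\sigma p)\neq0$ by Lemma \ref{lem:match}(a). This contradicts \eqref{eq:closed} and proves (iii.).
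\end{proof}

\section{Foliations with leaves of dimension at least 3}

In this section no volume is preserved. We use the parametric Kuperberg plug of \cite[\S3.3]{PPP}, which relies on Matsumoto's theorem \cite{Mat} that Kuperberg's plug traps an open set. After embedding it in a box and changing coordinates in the base, it takes the following form.

\begin{proposition}[\cite{PPP}]\label{prop:PPP}
There is a smooth family $Z_\tau$, $\tau\in[0,1]$, of non--singular fields on $\D^2\times[-1,1]$, equal to $\partial_z$ near the boundary, with $Z_0=\partial_z$. No $Z_\tau$ has a closed orbit. An orbit of $Z_\tau$ that enters at $(x,-1)$ and exits does so at $(x,1)$. The field $Z_1$ traps every orbit entering with $|x|\leq\frac12$.
\end{proposition}

We run Wilson's covering argument \cite{Wil} over the whole space $\FX=\FX_{ns}(M,\SF)$, which is separable and metrisable.

\begin{proof}[Proof of Theorem \ref{thm:fol}]
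Put $k=\dim M-3$, and write $\phi^X_t$ for the flow of $X$. A \emph{disc} will be an embedding of $\D^2\times\D^k$ in $M$ that sends each $\D^2\times\{y\}$ into a leaf. Its \emph{core} is the image of the product of the closed discs of radius $\frac12$. Since $n\geq3$, every point is the centre of a disc transverse to a given $X\in\FX$.

By compactness of $M$ and paracompactness of $\FX$, there are discs $D_i$, numbers $\varepsilon_i>0$, a locally finite sequence of open sets $O_i\subset\FX$, and closed sets $E_i\subset O_i$, such that:
\begin{itemize}
\item for $X\in O_i$, the flow of $X$ embeds $D_i\times[0,\varepsilon_i]$ in $M$;
\item every orbit of every $X$ meets the core of some $D_i$ with $X\in E_i$.
\end{itemize}

We replace each $D_i$, inductively, by smaller discs $D_a\subset D_i$ with heights $t_a\in(0,\varepsilon_i)$. These come with a locally finite family of open sets $O_a$, with $\overline{O_a}\subset O_i$, and closed sets $E_a\subset O_a$. We require that, for each $X$, the sections $\phi^X_{t_a}(D_a)$ with $X\in\overline{O_a}$ be pairwise disjoint. We also require that for $X\in E_i$ the cores of the new $D_a$ with $X\in E_a$ cover the core of $D_i$.

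The sections from earlier stages form a closed subset of $M\times\FX$, which each compact orbit arc meets finitely often. Take $X\in E_i$ and a point $x$ in the core of $D_i$. Then there are a small disc centred at $x$, a neighbourhood of $X$, and an interval of heights for which the corresponding sections miss the earlier ones. Cover the core by the interiors of finitely many of the small cores. Then pass to a countable locally finite refinement of the resulting cover of $E_i$, and shrink it to get the $E_a$. Choose the heights to be distinct, which makes the new sections disjoint from each other. This completes the induction. The whole family $(O_a)$ is locally finite because $(O_i)$ is.

A partition of unity gives a continuous $\delta:\FX\to(0,\infty)$ such that the boxes
\[ \{\phi^X_{t_a+\delta(X)z}(x,y):\ (x,y)\in D_a,\ |z|\leq1\},\qquad X\in\overline{O_a}, \]
are embedded and pairwise disjoint. Choose continuous functions $\rho_a:\FX\to[0,1]$, supported in $O_a$ and equal to $1$ on $E_a$. Choose a smooth $\chi:\D^k\to[0,1]$ equal to $1$ for $|y|\leq\frac12$ and to $0$ near the boundary. In each box $X=\delta(X)^{-1}\partial_z$. Define $h_\tau(X)$ by replacing this with
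\[ \delta(X)^{-1}Z_{\tau\rho_a(X)\chi(y)} \]
on each slice $y=\mathrm{const}$. The slices lie in leaves, so $h_\tau(X)\in\FX$. The map is continuous in $(\tau,X)$, and $h_0$ is the identity.

By Proposition \ref{prop:PPP}, a closed orbit of $h_\tau(X)$ gives a closed orbit of $X$ that is trapped in no box. Hence $h_\tau$ preserves $\FX_{no}(M,\SF)$. For $\tau=1$ every orbit of $X$ is trapped in some box, so $h_1(X)$ has no closed orbits. Thus $h_1$ is a homotopy inverse of $\iota$.
\end{proof}

\end{document}
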